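# The lisse and the rational minimal W-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Arakawa, Creutzig and Kawasetsu that a lisse minimal W-algebra of type D or E is rational exactly when its level is negative. We classify the simple modules of all these algebras, including the logarithmic ones. We also complete the list of lisse and of rational lisse minimal W-algebras for every simple Lie algebra.

## 1. Introduction

Let $\mathfrak g$ be a simple Lie algebra with highest root $\theta$, and assume $\kappa=k+h^\vee\neq0$. Write $V^k$ for the universal affine vertex algebra and $W^k=W^k(\mathfrak g,f_\theta)$ for the universal minimal W-algebra. Their simple quotients are $V_k$ and $W_k$. A *$W_k$-module* means a $\frac12\mathbb Z_{\ge0}$-gradable weak module. We call $W_k$ *rational* if all such modules are completely reducible, and *lisse* if it is $C_2$-cofinite.

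For $\mathfrak g$ of type $D_n$ $(n\ge4)$, $E_6$, $E_7$, $E_8$, let $a_i$ $(i\in\hat I)$ be the marks of the affine Dynkin diagram. Put $a=\max a_i$, so that $a=2,3,4,6$ respectively. Arakawa and Moreau [AM] proved that $W_k$ is lisse for every integer $k\ge-a$, and asked whether these algebras are rational. Arakawa, Creutzig and Kawasetsu [ACK, Conjecture 1] conjectured, for $D_4,E_6,E_7,E_8$, that **$W_k$ is rational if and only if $k<0$.**

### Previously known results

* At the collapsing level $k=-a$, the algebra $W_k$ is $\mathbb C$ in type E and $V_{n-4}(\mathfrak{sl}_2)$ in type $D_n$ [AM, AKMPP1].
* Kawasetsu [Kaw] proved rationality at $k=1-a$ for $D_4,E_6,E_7,E_8$. The case $(D_n,-1)$ is proved in [CFKLN].
* In type E at $k=2-a$, Sun verified rationality at the level of characters. It is remarked in [ACK, §1] that this can be made rigorous.
* Non-rationality for $k\ge0$ was recently proved in type D [ACKLS], by an orthosymplectic realization specific to that type. The classification of simple modules is left conjectural there.

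### Results

In types D and E the affine diagram is a tree. For nodes $i,j$, let $j=p_0,p_1,\dots,p_m=i$ be the path joining them, and put
$$w_{ij}=s_{p_m}\cdots s_{p_1}s_{p_0}.$$
Let $\Lambda_i$ be the affine fundamental weights, let $\rho=\sum\Lambda_i$, and write $L[\xi]=L(\xi-\rho)$. Let $P_+^m$ be the set of dominant integral weights of level $m$, which is empty for $m<0$. Let $H$ be the minimal quantum Hamiltonian reduction.

**Theorem A.** *Let $\mathfrak g$ be of type D or E, and let $k\ge-a$ be an integer.*

1. *The simple $W_k$-modules are, without repetition,*
$$H\big(L[w_{0j}(\nu+\rho-\Lambda_j)]\big),\qquad j\in\hat I,\quad \nu\in P_+^{k+a_j}.$$
2. *If $k<0$, then $W_k$ is rational.*
3. *If $k\ge0$, then $L_0$ acts non-semisimply on some $W_k$-module of finite length. In particular, $W_k$ is not rational.*

This proves the conjecture. Part 2 gives the new rational algebras $(E_7,-1)$, $(E_8,-3)$, $(E_8,-2)$, $(E_8,-1)$, and a proof in Sun's three cases. Part 3 gives three new infinite families of lisse logarithmic vertex algebras, of types $E_6,E_7,E_8$. Part 1 is new for $k\geq0$ even in type D.

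The number of simple modules is $\sum_j|P_+^{k+a_j}|$. In the rational type E cases it is:

| $k$ | $-6$ | $-5$ | $-4$ | $-3$ | $-2$ | $-1$ |
|---|---|---|---|---|---|---|
| $E_6$ | | | | 1 | 6 | 21 |
| $E_7$ | | | 1 | 4 | 13 | 32 |
| $E_8$ | 1 | 2 | 6 | 12 | 25 | 44 |

For $(D_n,-1)$ the formula gives $4(n-2)$, in agreement with [CFKLN].

**Theorem B.** *Let $\mathfrak g$ be any simple Lie algebra and $k\ne-h^\vee$. Then $W_k$ is lisse exactly in the following cases.*

| $\mathfrak g$ | $k$ |
|---|---|
| $A_1$ | $-2+p/q$ with $p,q\ge2$ coprime |
| $A_2,\ B_3$ | $-\frac32+\mathbb Z_{\ge0}$ |
| $C_n$ $(n\ge2)$ | $-\frac12+\mathbb Z_{\ge0}$ |
| $F_4$ | $-\frac52+\mathbb Z_{\ge0}$ |
| $G_2$ | $\{-\frac53,-\frac43\}+\mathbb Z_{\ge0}$ |
| $D_n,\ E_6,\ E_7,\ E_8$ | $-a+\mathbb Z_{\ge0}$ |

*All of these are rational, except those in the last row with $k\ge0$.*

Outside types A and $G_2$, the lisse list is due to [AM]. Theorem B proves parts (1) and (2) of [AM, Conjecture 4], which concern type A. It disproves part (3), which predicts that $W_k(G_2,f_\theta)$ is lisse at all integers $k\ge-1$. For $k\notin\mathbb Z_{\ge0}$, these questions are also covered by the results on $V_k$ in [ADS]. For $k\in\mathbb Z_{\geq0}$, the algebra $V_k$ gives no information, since $H(V_k)=0$.

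### Method

The key idea of [AKMPP2] is that, for $k\notin\mathbb Z_{\geq0}$, the functor $H$ is exact and kills no simple $\mathfrak g$-integrable module. Classification and complete reducibility can therefore be transported from $W_k$ to $V_k$. We transport them in the opposite direction. When $k\ge0$, we first replace $V_k$ by a quotient $U_k$ of $V^k$ of length two.

On the affine side, we determine the simple modules by three rules on Dynkin labels. These are affine versions of classical facts about primitive ideals, due to Duflo, Joseph and Vogan. The elements $w_{ij}$ form Lusztig's subregular cell. Its relevance to these levels appears in [BKK, SYZ], and [Jin2] treats the vacuum block of $V_{-1}(D_n)$. Our use of the Ramond Zhu algebra follows [AvE], and tensoring with integrable modules is suggested by [ACK].

## 2. Conventions and quoted results

Write $\hat I=I\sqcup\{0\}$, and let $\widehat W$ be the affine Weyl group. Affine weights are taken modulo $\delta$ unless stated otherwise. Thus $\xi$ is determined by its *labels* $\xi_i=\xi(\alpha_i^\vee)$. Call a node $i$ **good** for $\xi$ if $\xi_i\in\mathbb Z_{>0}$, and **bad** otherwise. Write $M[\xi]$ for the Verma module with simple quotient $L[\xi]$.

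Let $x=\theta^\vee/2$, let $\mathfrak g=\bigoplus\mathfrak g_s$ be the grading by $\operatorname{ad}x$, and write $\mathfrak g_0=\mathfrak g^\natural\oplus\mathbb Cx$ and $\mathfrak h=\mathfrak h^\natural\oplus\mathbb Cx$. Let $\mathbb O$ be the minimal nilpotent orbit. The associated variety of a vertex algebra $U$ is denoted $X_U$.

**(Q1)** [KW, Theorem 5.1] The algebra $W^k$ is freely generated by currents $J^b$ $(b\in\mathfrak g^\natural)$, fields $G^u$ $(u\in\mathfrak g_{-1/2})$ of weight $\frac32$, and the Virasoro field. One has $[J^b_m,G^u_r]=G^{[b,u]}_{m+r}$ and
$$[G^u_r,G^v_s]=-2\kappa\langle u,v\rangle L_{r+s}+(\text{modes of elements of the current subalgebra}),$$
where $\langle\,,\rangle$ is a nondegenerate $\mathfrak g^\natural$-invariant form.

**(Q2)** [A1, KW] The functor $H$ is exact on the category $\mathcal O^k$. Put $\lambda=\xi-\rho$. Then $H(M[\xi])$ is the Verma module of $W^k$ with highest weight
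$$\Big(\lambda|_{\mathfrak h^\natural},\ \frac{(\bar\lambda|\bar\lambda+2\bar\rho)}{2\kappa}-\bar\lambda(x)\Big).$$
The module $H(L[\xi])$ is zero if the node $0$ is good for $\xi$. Otherwise it is the simple quotient of $H(M[\xi])$. If $M$ is a module over a quotient $U$ of $V^k$, then $H(M)$ is an $H(U)$-module.

We note two consequences.

* The second entry above equals $\xi_0^2/4\kappa$ plus a function of the first. So $\xi$ and $\xi'$ give the same highest weight if and only if $\xi'\in\{\xi,s_0\xi\}$.
* By local composition series and Kac–Kazhdan linkage, every simple subquotient of $H(M[\xi])$ is $H(L[\xi'])$ for some $\xi'\in\widehat W\xi$.

**(Q3)** [A2] For a quotient $U$ of $V^k$, one has $X_{H(U)}=X_U\cap\mathcal S$, where $\mathcal S$ is the Slodowy slice at $f_\theta$.

**(Q4)** Let $U$ be a quotient of $V^k$ with Zhu algebra $\mathcal U(\mathfrak g)/\mathcal J$.

* Simple positive-energy Ramond twisted $H(U)$-modules correspond bijectively to simple modules of the Ramond Zhu algebra of $H(U)$ [DSK].
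* That algebra is the finite reduction of $\mathcal U(\mathfrak g)/\mathcal J$ [A3, Theorem 8.1]. Hence its modules are those modules $E$ of the finite W-algebra $\mathcal U(\mathfrak g,f_\theta)$ whose Skryabin $\mathfrak g$-module $\operatorname{Sk}E$ is killed by $\mathcal J$; see also [AvE].
* The map $\operatorname{Ann}E\mapsto\operatorname{Ann}\operatorname{Sk}E$ is an injection from the primitive ideals of $\mathcal U(\mathfrak g,f_\theta)$ to the primitive ideals of infinite codimension in $\mathcal U(\mathfrak g)$ [Pr].

**(Q5)** We use the following classical facts for a reductive Lie algebra [Ja].

* Every primitive ideal is the annihilator of a simple highest weight module.
* If $i$ is bad for $\xi$, then $\operatorname{Ann}L[\xi]\subset\operatorname{Ann}L[s_i\xi]$.
* A proper inclusion of primitive ideals strictly lowers the dimension of the associated variety.
* The associated variety of the annihilator of a Verma module is the nilpotent cone.

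**(Q6)** [AM, §§2, 4 and Theorem 1.2] Let $\mathfrak g$ be of type D or E, and let $k\ge-a$ be an integer. Then $W_k$ is lisse. For the highest root $\theta_t$ of each simple factor of $\mathfrak g^\natural$, there is an element
$$q_t=\sum_{\beta+\gamma=\theta+\theta_t}\pm e_\beta e_\gamma\in\operatorname{Sym}^2\mathfrak g$$
such that $q_t(-1)^{N_t}\mathbf 1$ is singular in $V^k$ for some $N_t\ge1$. The $\mathfrak g$-module generated by the $q_t$ has zero locus $\overline{\mathbb O}$.

### The algebra $U_k$

If $k\notin\mathbb Z_{\ge0}$, put $U_k=V_k$. If $k\in\mathbb Z_{\ge0}$, the maximal ideal of $V^k$ is generated by the singular vector $e_\theta(-1)^{k+1}\mathbf 1$. It therefore has a unique maximal submodule $N'$, and we put $U_k=V^k/N'$. In this case the composition factors of $U_k$ are $V_k$ and $L[s_0(k\Lambda_0+\rho)]$.

In both cases, (Q2) shows that $H(U_k)$ is a simple quotient of $W^k$. Hence
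$$H(U_k)=W_k.$$

Call a nonzero quotient $U$ of $V^k$ **small** if $X_U\subset\overline{\mathbb O}$.

**Lemma 2.1** (compare [AM2, Theorem 1.4]). *If $W_k$ is lisse, then $U_k$ is small.*

*Proof.* By (Q3), $X_{U_k}\cap\mathcal S=\{f_\theta\}$. Let $G$ be the adjoint group. An irreducible component $Y\ne\{0\}$ of $X_{U_k}$ is a closed $G$-stable cone, so it contains $f_\theta$. Since $G\mathcal S$ is open in $\mathfrak g$, the set $Y\cap G\mathcal S=\mathbb O$ is dense in $Y$. ∎

## 3. Three rules for highest weights

Let $U=V^k/N$ be any quotient, and put
$$\Xi(U)=\{\xi\text{ of level }\kappa:\ L[\xi]\text{ is a }U\text{-module}\}.$$

Fix a subset $\Sigma\subsetneq\hat I$. Choose a real $y\in\mathfrak h$ such that the grading $\deg e_\beta(n)=n+\beta(y)$ vanishes on $\alpha_i$ for $i\in\Sigma$ and is positive on the other simple roots. The sign of the degree gives a decomposition
$$\mathfrak g[t^{\pm1}]\oplus\mathbb CK=\mathfrak u_-\oplus\mathfrak l_\Sigma\oplus\mathfrak u_+,$$
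where $\mathfrak l_\Sigma$ is reductive with Dynkin diagram $\Sigma$.

Setting $t=1$ identifies $\mathfrak l_\Sigma/\mathbb CK$ with a reductive subalgebra $\mathfrak g_\Sigma\subset\mathfrak g$. Put $A_\Sigma=\mathcal U(\mathfrak l_\Sigma)/(K-k)$, so that $\operatorname{gr}A_\Sigma=\operatorname{Sym}\mathfrak g_\Sigma$. The top-degree part of $L[\xi]$ is the simple highest weight $\mathfrak l_\Sigma$-module, which we denote $L_\Sigma[\xi]$.

**Lemma 3.1.** *There is a linear map $\pi:V^k\to A_\Sigma$ with the following properties.*

(a) *$\xi\in\Xi(U)$ if and only if $\pi(N)$ annihilates $L_\Sigma[\xi]$.*

(b) *If $\xi\in\Xi(U)$, the associated variety of $\operatorname{Ann}L_\Sigma[\xi]$ lies in $X_U\cap\mathfrak g_\Sigma$.*

For $\Sigma=I$ this is Zhu's map. In general it is the twisted analogue.

*Proof.* Let $u\in V^k$ have conformal weight $m$ and $\mathfrak h$-weight $\gamma$. The mode $u_{(n)}$ has degree $n-m+1+\gamma(y)$. Let $o(u)$ be the mode of degree zero, or $0$ if there is none.

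Induce the left regular $A_\Sigma$-module from $\mathfrak l_\Sigma\oplus\mathfrak u_+$ to the affine Lie algebra. On its top part $A_\Sigma$, the operator $o(u)$ commutes with right multiplication. So it is left multiplication by an element $\pi(u)$. By universality of the induced module, $o(u)$ acts on $T=L_\Sigma[\xi]$ as $\pi(u)$.

(a) Necessity is clear. Conversely, suppose $\pi(N)T=0$. The span $\mathcal N$ of all modes of elements of $N$ is stable under brackets with currents. Hence
$$\mathcal N\,L[\xi]=\mathcal U(\mathfrak u_-)\,\mathcal N\,T,$$
and this is a submodule. It lies in degrees strictly below that of $T$, so it is zero.

(b) Let $b$ be a root vector or a Cartan element. In the normally ordered product defining $Y(b(-m-1)u,z)$, move finitely many modes so that $b(n)$ stands on the right exactly when $\deg b(n)\ge0$. The commutators that arise are
$$[b(n),Y(u,z)]=\sum_{j\ge0}\binom njz^{n-j}Y(b(j)u,z).$$
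Modes of positive degree kill the top part, so
$$\pi(b(-m-1)u)=\binom{-n_0-1}{m}\pi(u)\,b(n_0)+\sum_{j\ge0}c_j\,\pi(b(j)u)$$
for some scalars $c_j$. Here $b(n_0)$ is the mode of $b$ of degree zero, and the first term is absent if there is no such mode.

The operators $b(j)$ with $j\ge0$ do not increase PBW length. By induction, $\pi$ maps monomials of length at most $d$ into filtration degree $d$. Moreover, the degree $d$ symbol of $\pi(b_1(-1)\cdots b_d(-1)\mathbf 1)$ is the restriction of the polynomial $b_1\cdots b_d$ to $\mathfrak g_\Sigma$.

Suppose $P\in\operatorname{Sym}^d\mathfrak g$ vanishes in $U/C_2(U)$. Then $N$ contains an element equal to $P(-1)\mathbf 1$ modulo monomials of length less than $d$. Thus $P|_{\mathfrak g_\Sigma}\in\operatorname{gr}\operatorname{Ann}L_\Sigma[\xi]$. ∎

**Proposition 3.2.** *Let $\xi\in\Xi(U)$.*

**(R1)** *If $i$ is bad for $\xi$, then $s_i\xi\in\Xi(U)$.*

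**(R2)** *Let $i,j$ be joined by a simple edge. If $\xi_i,\xi_j\in\mathbb Z$ and $\xi_i\le0<\xi_i+\xi_j$, then $s_j\xi\in\Xi(U)$.*

**(R3)** *Let $U$ be small and $\mathfrak g$ simply laced of rank at least $2$. If two distinct nodes $i,j$ are both bad for $\xi$, then they are adjacent and $\xi_i+\xi_j\in\mathbb Z_{>0}$. In particular, an integral $\xi$ has at most one bad node.*

*Proof.* (R1) Apply (Q5) and Lemma 3.1(a) with $\Sigma=\{i\}$.

(R2) Take $\Sigma=\{i,j\}$. The node $j$ is bad for $s_j\xi$, so
$$\operatorname{Ann}L_\Sigma[s_j\xi]\subset\operatorname{Ann}L_\Sigma[\xi].$$
Each of the two weights has exactly one good node in $\Sigma$. So both modules are infinite-dimensional quotients of parabolic Verma modules for maximal parabolics of $\mathfrak{sl}_3$. Both annihilators therefore have associated variety of dimension $4$. By (Q5) they are equal, and Lemma 3.1(a) applies.

(R3) Take $\Sigma=\{i,j\}$. If the conclusion fails, then $\xi$ is antidominant for $\mathfrak l_\Sigma$, and $L_\Sigma[\xi]$ is a Verma module. By (Q5) and Lemma 3.1(b), $X_U$ contains a regular nilpotent element of $\mathfrak g_\Sigma$. The semisimple element of its $\mathfrak{sl}_2$-triple has squared length $4$ or $8$. For an element of $\mathbb O$ this squared length is $2$, a contradiction. ∎

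## 4. Small quotients in types D and E

**In Sections 4–7, $\mathfrak g$ has type D or E, and $k\ge-a$ is an integer.** We number the nodes so that $1$ is the unique neighbour of $0$. By (Q6) and Lemma 2.1, $U_k$ is small.

A **family** of level $k$ is a pair $(j,\mu)$, where $\mu$ is an integral weight of level $\kappa$ with $\mu_j\ge0$ and $\mu_i>0$ for all $i\ne j$. Equivalently,
$$\mu=\nu+\rho-\Lambda_j,\qquad\nu\in P_+^{k+a_j}.$$
Its **members** are the weights $w_{ij}\mu$, $i\in\hat I$. Since $\sum a_i\mu_i=k+\sum a_i$, we have:

$$\text{if }k<0,\text{ then }\mu_j=0,\text{ so }\mu\text{ determines }j.\tag{1}$$

For the path $j=p_0,\dots,p_m=i$, put $\sigma_t=\mu_{p_0}+\dots+\mu_{p_t}$. Induction on $m$ gives the labels of $w_{ij}\mu$:

* $-\sigma_m\le0$ at the node $i$;
* $\mu_{p_{t+1}}>0$ at $p_t$, for $t<m$;
* $\mu_l+\sigma_t>0$ at a node $l$ off the path and adjacent to $p_t$;
* $\mu_l>0$ at every other node $l$.

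Thus $i$ is the unique bad node of $w_{ij}\mu$.

Distinct families have distinct members $w_{0j}\mu$. Indeed, $\mu$ is the dominant weight in the $\widehat W$-orbit. If it has a zero label, that label determines $j$. Otherwise its stabilizer is trivial, and $w_{0j}$ determines $j$.

**Proposition 4.1.** *Let $U$ be a small quotient of $V^k$.*

(a) *If one member of a family lies in $\Xi(U)$, then all its members do.*

(b) *Every $\xi\in\Xi(U)$ either has no bad node or is a member of a family.*

*Proof.* (a) Let $i,i'$ be adjacent, with $i'$ farther from $j$. Put $\xi=w_{ij}\mu$, so that $w_{i'j}\mu=s_{i'}\xi$. We have $\xi_i\le0$ and $\xi_i+\xi_{i'}=\mu_{i'}>0$. So (R2) leads from $\xi$ to $s_{i'}\xi$, and (R1) leads back.

(b) We first show that $\xi$ is integral. Suppose $\xi_i\notin\mathbb Z$, and let $j$ be adjacent to $i$. Both $\xi$ and $s_i\xi$ lie in $\Xi(U)$, and at least one has a non-integral label at $j$. Repeating this, we obtain $\eta\in\Xi(U)$ with a non-integral label at a branch node $b$.

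The node $b$ has at least three neighbours, and they are pairwise non-adjacent. By (R3), at least two of them are good for $\eta$. Both are then bad for $s_b\eta\in\Xi(U)$, contradicting (R3).

So $\xi$ is integral and has at most one bad node. Suppose it has one, say $i$. We induct on the number of positive real roots that pair negatively with $\xi$. This number is finite because $\kappa>0$.

If $\xi_i=0$, then $\xi$ is a member of the family $(i,\xi)$. Otherwise put $\eta=s_i\xi\in\Xi(U)$. If $\eta$ has no bad node, then $\xi$ is a member of $(i,\eta)$.

In the remaining case, the bad node $i'$ of $\eta$ is adjacent to $i$. By induction, $\eta=w_{i'j}\mu$ for some family $(j,\mu)$. Suppose $i$ lies on the path from $j$ to $i'$. Then $\eta=s_{i'}\zeta$ with $\zeta=w_{ij}\mu$, and
$$\xi_{i'}=\eta_{i'}+\eta_i=\zeta_i\le0.$$
This is impossible, since $i$ is the only bad node of $\xi$. So $i$ is off that path, and $\xi=s_iw_{i'j}\mu=w_{ij}\mu$. ∎

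**Proposition 4.2.** *Every small quotient $U$ of $V^k$ is a quotient of $U_k$.*

*Proof.* Put $\xi^\circ=k\Lambda_0+\rho$. Let $L[\xi]$ be a simple subquotient of the maximal ideal of $U$. Then $\xi\in\Xi(U)\cap\widehat W\xi^\circ$, and all nodes in $I$ are good for $\xi$. Also $\xi\ne\xi^\circ$, because the lowest conformal weight of $L[\xi]$ is positive.

Suppose $k<0$. Then every weight of level $\kappa$ has a bad node. By Proposition 4.1, both $\xi$ and $\xi^\circ$ have the form $w_{0j}\mu$. They lie in one orbit, so they have the same $\mu$, and by (1) the same $j$. This contradiction shows that $U$ is simple.

Suppose $k\ge0$. Then $\xi^\circ$ is dominant and regular, so $\xi=w_{0j}\xi^\circ$ for some $j$. We now restore the $\delta$-component of the weights. By complete reducibility under $\mathfrak g$, the module $V^k$ has a $\mathfrak g$-highest vector of weight $k\Lambda_0-\gamma$, where $\gamma=\xi^\circ-w_{0j}\xi^\circ$. The support of $\gamma$ is exactly the path from $0$ to $j$. Say this path has $m+1$ nodes.

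Consider the sum of the weight spaces $(V^k)_{k\Lambda_0-\gamma'}$ with $\gamma'$ supported in this path. By PBW, it is the symmetric algebra of the standard representation of the $\mathfrak{sl}_{m+1}$ attached to the nonzero nodes of the path. Its only highest vectors are multiples of the $f_0^n\mathbf 1$, where $f_0=e_\theta(-1)$. Hence $j=0$, and $L[s_0\xi^\circ]$ occurs at most once in $U$. So the kernel of $V^k\to U$ contains $N'$. ∎

For $k<0$, Proposition 4.2 and (Q6) recover the description of the maximal ideal of $V^k$ obtained in [Jin1].

**Corollary 4.3.** *If $M$ is a $U_k$-module and $\nu\in P_+^m$, then $M\otimes L(\nu)$ is a $U_{k+m}$-module.*

*Proof.* The module $L(\nu)$ is a $V_m$-module. By Proposition 4.2, it suffices to show that the image of the diagonal map $V^{k+m}\to U_k\otimes V_m$ is small.

A singular vector of positive degree in $U_k$ has $\mathfrak h$-weight $(k+1)\theta$. Hence the vectors $q_t(-1)^{N_t}\mathbf 1$ vanish in $U_k$.

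The roots $\beta$ occurring in $q_t$ satisfy $(\beta|\theta+\theta_t)=2$. No sum of two of them is a root or zero, so the corresponding $e_\beta(-1)$ commute. They also act locally nilpotently on $V_m$.

On the tensor product, $q_t(-1)$ acts as $q_t(-1)\otimes1$ plus terms that each contain a factor $1\otimes e_\beta(-1)$. All these operators commute, so a high power of $q_t(-1)$ kills $\mathbf 1\otimes\mathbf 1$. The associated variety of the image is therefore a $G$-stable set on which every $q_t$ vanishes. By (Q6), the image is small. ∎

## 5. The simple modules

The currents of the simple factors of $\mathfrak g^\natural$ have levels $k_t\in\mathbb Z_{\ge0}$. These are $k+a$ in type E, and $k+n-2$ and $k+2$ in type $D_n$.

For $e=e_{\theta_t}$ we have $(\operatorname{ad}e)^2\mathfrak g_{-1/2}=0$. It follows from (Q1) that $(J^e_{-1})^{k_t+1}\mathbf 1$ is killed by all positive modes of $W^k$, so it vanishes in $W_k$. By [DLM]:

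**(Int)** *Every $W_k$-module is a direct sum of integrable highest weight $\widehat{\mathfrak g^\natural}$-modules from a fixed finite list.*

Say that a family of level $k$ **occurs** if its members lie in $\Xi(U_k)$.

**Proposition 5.1.** *The simple $W_k$-modules are, without repetition, the modules $H(L[w_{0j}\mu])$ for the families $(j,\mu)$ that occur.*

*Proof.* Let $F$ be the number of families that occur. By (Q2), the listed modules are $F$ pairwise non-isomorphic simple $W_k$-modules. We show that there are at most $F$ simple modules.

*Step 1: passage to the Ramond sector.* Put $\varpi=\alpha_1^\vee-x\in\mathfrak h^\natural$. Its eigenvalues are integers on $\mathfrak g^\natural$ and lie in $\frac12+\mathbb Z$ on $\mathfrak g_{-1/2}$. Hence $e^{2\pi iJ_0^\varpi}=e^{2\pi iL_0}$ on $W_k$.

Li's spectral flow [Li] by $J^\varpi$ is therefore an invertible operation from weak modules to Ramond twisted weak modules. It replaces $L_0$ by $L_0+J_0^\varpi$ plus a constant.

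Let $L_0^\natural$ be the Sugawara operator of $\widehat{\mathfrak g^\natural}$. On a simple $W_k$-module, (Int) shows that the eigenvalues of both $L_0-L_0^\natural$ and $L_0^\natural+J_0^\varpi$ have real parts bounded below. So the twisted module has positive energy.

The Ramond Zhu algebra of $W_k$ is finite-dimensional, since $W_k$ is lisse. Its simple modules are thus determined by their annihilators. Apply (Q4) to $U_k$. The number of simple $W_k$-modules is then at most the number of primitive ideals $\mathcal P\supset\mathcal J$ of infinite codimension in $\mathcal U(\mathfrak g)$.

*Step 2: counting primitive ideals.* By (Q5), such an ideal is $\operatorname{Ann}L_I[\xi]$ for some $\xi$ of level $\kappa$ with a bad node $i\in I$. By Lemma 3.1(a), $\xi\in\Xi(U_k)$. By Proposition 4.1, $\xi=w_{ij}\mu$ for a family that occurs.

Let $i,i'\in I$ be adjacent, with $i'$ farther from $j$. Then (Q5) gives
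$$\operatorname{Ann}L_I[w_{i'j}\mu]\subset\operatorname{Ann}L_I[w_{ij}\mu].$$
Both ideals have infinite codimension. By Lemma 3.1(b), both have associated variety $\overline{\mathbb O}$, so they are equal. The finite diagram $I$ is connected, so each family contributes only one ideal. ∎

**Proposition 5.2.** *Every family occurs.*

*Proof.* Let $B_j$ denote the family $(j,\rho-\Lambda_j)$, of level $-a_j$.

*Reduction to the $B_j$.* Suppose $B_j$ occurs. Then $L(-\Lambda_j)$ is a $U_{-a_j}$-module. Let $(j,\mu)$ be a family of level $k$, with $\mu=\nu+\rho-\Lambda_j$. By Corollary 4.3, $L(-\Lambda_j)\otimes L(\nu)$ is a $U_k$-module.

Its highest vector $v'\otimes v''$ has weight $\mu-\rho$. The vector $f_j^{\mu_j}(v'\otimes v'')$ is singular of weight $s_j\mu-\rho$. It is nonzero because $f_j^{\mu_j}v'\ne0$. So $(j,\mu)$ occurs.

*Moving along a leg.* Let $l=p_1,\dots,p_d=b$ be the path from a leaf $l$ to the nearest branch node $b$. Then $a_{p_m}=ma_l$ and $a_b=a$. The label formulas of Section 4 give
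$$w_{l,p_m}(\rho-\Lambda_{p_m})=\rho-m\Lambda_l.\tag{2}$$
If $B_b$ occurs, then $L(-d\Lambda_l)$ is a $U_{-a}$-module. Tensoring with $L((d-m)\Lambda_l)$ shows that $L(-m\Lambda_l)$ is a $U_{-ma_l}$-module. By (2), every $B_{p_m}$ then occurs.

*Type E.* Take $l=0$, so that $d=a$. Since $L(-a\Lambda_0)=U_{-a}$, equation (2) shows that $B_b$ occurs. Every node lies on a leg ending at $b$.

*Type $D_n$.* The families of level $-2$ are the $n-3$ families $B_j$ with $a_j=2$. This level is collapsing: $W_{-2}\cong V_{n-4}(\mathfrak{sl}_2)$ [AKMPP1]. That algebra has $n-3$ simple modules, so all these families occur by Proposition 5.1. The remaining nodes are leaves, and the leg argument applies to them. ∎

Propositions 5.1 and 5.2 prove **Theorem A(1)**.

## 6. Rationality for $k<0$

Let $\mathcal C$ be the category of $W_k$-modules that are direct sums of finite-dimensional generalized $L_0$-eigenspaces, with spectrum in finitely many sets $c+\frac12\mathbb Z_{\ge0}$. It is closed under taking contragredients. Its objects have finite length, since there are finitely many simple modules.

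Every $W_k$-module is a sum of submodules in $\mathcal C$. To see this, take a homogeneous vector. The positive modes of the generators produce from it a finite-dimensional graded space. Filtering that space by degree gives a finite filtration of the cyclic submodule. Each quotient in the filtration is generated by finitely many vectors killed by all positive modes. Since $W_k$ is lisse, its Zhu algebra is finite-dimensional, and PBW shows that each quotient lies in $\mathcal C$.

It therefore suffices to split all extensions of simple modules in $\mathcal C$. We follow the scheme of [AKMPP2, §5]: highest weight modules, self-extensions, and duality.

**Lemma 6.1.** *If $k<0$, every highest weight $W_k$-module $M$ is simple.*

*Proof.* By Theorem A(1) and (Q2), $M$ is a quotient of $H(M[w_{0j}\mu])$ for some family $(j,\mu)$. A simple subquotient of $M$ is $H(L[w_{0j'}\mu'])$ for some family $(j',\mu')$.

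By (Q2), $\mu'\in\widehat W\mu$. Both weights are dominant, so $\mu'=\mu$. By (1), $j'=j$. Thus every simple subquotient has the same highest weight as $M$, and this weight has multiplicity one in $M$. ∎

The next lemma is in the spirit of [GK].

**Lemma 6.2.** *Let $0\to E\to M\to E\to0$ be exact in $\mathcal C$, with $E$ simple. Let $Y$ be the two-dimensional space of $\mathfrak g^\natural$-highest vectors in the lowest generalized $L_0$-eigenspace of $M$. Then $L_0$ acts on $Y$ by a scalar.*

*Proof.* Write $L_0|_Y=\Delta+\epsilon$, with $\epsilon$ nilpotent. Let $u=e_{-\alpha_1}$ be the highest vector of $\mathfrak g_{-1/2}$, and let $\omega\neq0$ be its $\mathfrak h^\natural$-weight. Choose $u'$ of weight $-\omega$ with $\langle u',u\rangle\ne0$. Put
$$A=G^u_{-1/2},\qquad B=G^{u'}_{1/2}.$$

Let $z=\bar\rho^\vee-(h^\vee-1)x\in\mathfrak h^\natural$. Then $2\omega(z)=h^\vee-3>0$, and every other weight of $\mathfrak g_{-1/2}$ takes a smaller value on $z$.

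A positive root $\alpha$ of $\mathfrak g^\natural$ satisfies $\alpha\le\theta-2\alpha_1$. The inequality is strict because $\theta-2\alpha_1$ is not a root. Hence
$$0<\alpha(z)=\operatorname{ht}\alpha<h^\vee-3.$$

Grade $M$ by the generalized eigenvalues of $(h^\vee-3)L_0-J^z_0$. By the inequalities above, $A$ has degree $0$, and every other PBW creation operator has positive degree. The module $M$ is generated by $Y$, so its lowest component in this grading is $\mathbb C[A]Y$.

The raising operators of $\widehat{\mathfrak g^\natural}$ have negative degree. So each $A^nY$ consists of $\widehat{\mathfrak g^\natural}$-singular vectors. Their weights are distinct for distinct $n$, and (Int) gives $A^nY=0$ for large $n$.

By (Q1), $[B,A]$ acts on $A^nY$ as $cL_0$ plus a scalar, where $c=-2\kappa\langle u',u\rangle\ne0$. Since $BY=0$, there are scalars $b_n$ with
$$BA^ny=A^{n-1}(b_n+nc\,\epsilon)y\qquad(y\in Y).\tag{3}$$

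Choose a basis $y_0,y_1$ of $Y$ with $y_0$ in the submodule $E$. Then $\epsilon y_0=0$ and $\epsilon y_1=\tau y_0$ for some scalar $\tau$. Let $n\ge1$ be minimal with $A^ny_0=0$. By (3), $b_n=0$.

The vector $A^ny_1$ maps to zero in the quotient $E$, so it lies in the submodule $E$. By its degree and weight, it is a multiple of $A^ny_0=0$. Now (3) gives $0=nc\,\tau A^{n-1}y_0$, so $\tau=0$. ∎

**Proof of Theorem A(2).** Let $0\to E'\to M\to E''\to0$ be an extension of simple modules with lowest conformal weights $\Delta'$ and $\Delta''$. Passing to contragredients if necessary, assume $\Delta''-\Delta'\notin\frac12\mathbb Z_{>0}$. Then all positive modes kill the generalized eigenspace $M_{\Delta''}$.

Lift the highest vector of $E''$ to a $\mathfrak g^\natural$-highest weight vector $y\in M_{\Delta''}$. If $E'\not\cong E''$, the lift is unique, so $y$ is an $L_0$-eigenvector. If $E'\cong E''$, it is an eigenvector by Lemma 6.2.

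In both cases $y$ generates a highest weight module. This module is simple by Lemma 6.1, so it splits the sequence. ∎

**Corollary 6.3.** *For $-a\le k\le-1$, the simple highest weight $V_k$-modules are exactly the*
$$L[w_{ij}(\nu+\rho-\Lambda_j)],\qquad i,j\in\hat I,\quad\nu\in P_+^{k+a_j}.$$
*The $\mathfrak g$-locally finite $V_k$-modules in $\mathcal O^k$ form a semisimple category, whose simple objects are those with $i=0$.*

*Proof.* The list follows from Propositions 4.1 and 5.2. By [AKMPP2, Theorem 1.2], the category is semisimple whenever $k\notin\mathbb Z_{\ge0}$ and $W_k$ is rational. ∎

## 7. Logarithmic modules for $k\ge0$

**Proof of Theorem A(3).** By Corollary 4.3,
$$M=L(-\Lambda_0)\otimes L((k+1)\Lambda_0)$$
is a $U_k$-module. It lies in $\mathcal O^k$, with the derivation $d$ acting diagonally, and it has a nondegenerate contravariant form.

The operator $f_0$ is injective on $L(-\Lambda_0)$, because the vectors on which it is locally nilpotent form a proper submodule. Filtering by the weights of the second factor shows that $f_0$ is injective on $M$.

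Let $\Omega=L_0^{\mathrm{Sug}}+d$ be the Casimir operator of the diagonal action. It is an endomorphism of $M$ in $\mathcal O^k$. Let $T_n$ be the weight space of weight $k\Lambda_0-n\alpha_0$, with the $\delta$-component included. Every positive root vector other than $e_0$ kills $T_n$. The usual formula for the Casimir operator therefore gives
$$\kappa\,\Omega|_{T_n}=n(n-k-1)+f_0e_0.$$

So on $T_{k+1}$, the operator $\kappa\Omega=f_0e_0$ is symmetric and has kernel $\ker e_0$. The nonzero singular vector
$$v=f_0^{k+1}(\mathbf 1\otimes\mathbf 1)$$
lies in this kernel. It is also orthogonal to the kernel, since it lies in the image of $f_0$. The image of a symmetric operator is the orthogonal complement of its kernel. Hence $v=\Omega v'$ for some $v'\in T_{k+1}$, and $\Omega^2v'=0$.

Let $M_0$ be the direct summand of $M$ on which $\Omega$ is locally nilpotent. It has finite length, because $\Xi(U_k)$ is finite and weight spaces are finite-dimensional. So $H(M_0)$ is a $W_k$-module of finite length.

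The submodule $\Omega M_0$ contains $v$. It therefore has the subquotient $L[s_0(k\Lambda_0+\rho)]$, which $H$ does not kill. By exactness, the locally nilpotent operator $H(\Omega)$ is nonzero on $H(M_0)$.

On the BRST complex of $M_0$, the operator $L_0$ is the sum of $\Omega$ and a diagonalizable operator built from $d$, $x$ and the ghost gradings. The two summands commute with each other and with the differential. So $H(\Omega)\ne0$ is the nilpotent part of $L_0$ on $H(M_0)$. ∎

## 8. Proof of Theorem B

For $A_1$, the statement is the classical one for the Virasoro algebra. By [AM], the lisse levels in types B, C, D, E and F are exactly those in the table. In type $G_2$, [AM] shows that the only other possible lisse levels are the integers $k\ge-1$.

The levels in the first five rows are admissible, with $X_{V_k}=\overline{\mathbb O}$. The corresponding $W_k$ are lisse [A2] and rational [AvE, McR]. The last row is Theorem A.

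It remains to exclude the unlisted levels of $A_n$ $(n\ge2)$ and the integer levels of $G_2$. Assume that $W_k$ is lisse, so that $U_k$ is small. Put $\xi=k\Lambda_0+\rho$ and $\Xi=\Xi(U_k)$. Then $s_0\xi\in\Xi$. This follows from (R1) if $k\notin\mathbb Z_{\ge0}$, and from the construction of $U_k$ otherwise.

**Type $A_n$, $n\ge2$.** The weight $s_0\xi$ has label $k+2$ at both nodes $1$ and $n$. If these nodes are bad, (R3) forces $n=2$ and $2k+4\in\mathbb Z_{>0}$. Thus $k\in-\frac32+\mathbb Z_{\ge0}$, which is in the table.

Otherwise $k$ is an integer with $k\ge-1$. Read node numbers modulo $n+1$, and put
$$\eta^{(-1)}=\xi,\qquad\eta^{(m)}=s_m\eta^{(m-1)}\quad(m\geq0).$$
We claim that $\eta^{(m)}\in\Xi$ and $\eta^{(m)}_m\le0$ for all $m\ge0$. This holds for $m=0$. If it holds up to $m$, then
$$\eta^{(m)}_m+\eta^{(m)}_{m+1}=\eta^{(m-1)}_{m+1}>0.$$
Indeed, for $m=0$ the right side is $1$. For $m\ge1$, (R3) shows that $m-1$ is the only bad node of $\eta^{(m-1)}$.

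Now (R2) gives $\eta^{(m+1)}\in\Xi$, and
$$\eta^{(m+1)}_{m+1}=-\eta^{(m)}_{m+1}<\eta^{(m)}_m.$$
This proves the claim, and it shows that $\Xi$ is infinite.

On the other hand, $X_{U_k}$ lies in the nilpotent cone. So the centre of $\mathcal U(\mathfrak g)$ has finite-dimensional image in the Zhu algebra of $U_k$, as in [AM]. Only finitely many central characters occur, and $\Xi$ is finite. This is a contradiction.

**Type $G_2$, $k\in\mathbb Z_{\ge-1}$.** The node $0$ is joined by a simple edge to the long simple root $\alpha_1$. The labels of $s_0\xi$ at these two nodes are $-k-1$ and $k+2$. By (R2), $s_1s_0\xi\in\Xi$.

The $\mathfrak g$-module $L_I[s_1s_0\xi]$ is infinite-dimensional and has regular integral infinitesimal character. By [BV], the associated variety of its annihilator is the closure of a nonzero special nilpotent orbit. By Lemma 3.1(b), this orbit must be $\mathbb O$. But the minimal orbit of $G_2$ is not special. This contradiction completes the proof. ∎

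**Remark 8.1.** The integer levels $k\ge-1$ of $G_2$ satisfy the numerical lisse criterion stated in the arXiv version of [AM2, Theorem 10.4]. That criterion therefore fails in type $G_2$. Here is an independent check at $k=-1$, where $\mathfrak g^\natural=\mathfrak{sl}_2$ has level $2$.

Let $u$ be the lowest vector of $\mathfrak g_{-1/2}=\operatorname{Sym}^3\mathbb C^2$, and let $e$ be the raising element of $\mathfrak g^\natural$. Commuting the currents to the left gives
$$(G^u_{3/2})^2(J^e_{-1})^3\mathbf 1=-G^u_{3/2}\,G^{(\operatorname{ad}e)^3u}_{-3/2}\mathbf 1.$$
By [AKMPP1], the right side is a nonzero multiple of $(k+\frac43)(k+\frac53)\mathbf 1$. So $(J^e_{-1})^3\mathbf 1\ne0$ in $W_{-1}(G_2,f_\theta)$. The currents are therefore not integrable, although their level is a positive integer.
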